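\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\cH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\newcommand{\pd}{\partial}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}

\title[Blow-up for the forced KP-II equation]{Blow-up for the three-dimensional KP-II equation with a smooth force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a solution of the Kadomtsev--Petviashvili II equation on $\R^3$ which starts from rest and blows up in finite time, in $L^\infty$ and in the scaling critical Sobolev space, under a force that stays in $H^\infty$ up to and including that time. The singularity is an infinite cascade of resonant four-wave interactions, each of which nearly doubles the frequency of a pair of wave packets.
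\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for the Kadomtsev--Petviashvili II equation in three space dimensions,
\begin{equation}\label{KP}
\left\{\begin{array}{l}
\pd_tu+\pd_x^3u+\pd_x^{-1}\Delta_yu+u\pd_xu=f,\qquad u:[0,T)\times\R_x\times\R^2_y\to\R,\\
u(0)=u_0 .
\end{array}\right.
\end{equation}
For $f=0$ the $L^2$ norm is conserved and the Hamiltonian is indefinite. The scaling $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda^2y)$ preserves $\dot H^{1/2}_xL^2_y$, so the problem is supercritical.

With one transverse variable, Bourgain \cite{B} proved global well-posedness in $L^2$. The theory now extends below $L^2$ \cite{HHK,HST} and includes large data scattering \cite{Ch}. In three dimensions, local solutions were obtained by Tzvetkov \cite{Tz}, by Isaza, L\'opez and Mej\'ia \cite{ILM}, and in almost the whole subcritical range by Hadac \cite{Ha}. Koch and Li \cite{KL} proved global existence and scattering for small data in critical spaces. Gr\"unrock, Panthee and Drumond Silva \cite{GPS} treated the cylinder $\T\times\R^2$ with dispersion $|D_x|^\alpha\pd_x$; see also \cite{G} for the torus. Their local theory reaches $L^2$, and is therefore global, when $\alpha>3$. For the physical value $\alpha=2$ it stops half a derivative above $L^2$. These works leave open whether large smooth solutions remain smooth.

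We show that they need not, if a smooth force is allowed. For every $T>0$ there is $f\in C^\infty([0,T];H^\infty(\R^3))$ such that the solution of \eqref{KP} with $u_0=0$ is smooth on $[0,T)$ and
\[
(T-t)^{2/3}\|u(t)\|_{L^\infty}\to\infty,\qquad \|u(t)\|_{H^{1/2}_xL^2_y}\to\infty\qquad(t\to T).
\]
To our knowledge this is the first blow-up result for \eqref{KP} in $H^\infty$. It rules out any proof of global regularity that tolerates smooth forcing, as arguments based on a conserved norm do. We do not remove the force: the case $f=0$ remains open. Nor do we treat the cylinder.

The mechanism is as follows. Two wave packets, the \emph{pumps}, cross a hyperplane in space-time on which they are in four-wave resonance with a \emph{signal} and an \emph{idler}. The force supplies these two at a size smaller than any inverse power of their frequency. The equation amplifies them until about three quarters of each pump is used up. Two parts of the interaction region emit two different signals, which later meet and act as the next pumps. The tilt of the hyperplane compresses them. Each step nearly doubles the frequency and keeps about $60\%$ of $\int u^2$, so the critical norm grows.

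Singularities with a smooth source, built from successively amplified oscillations, go back to C\'ordoba and Mart\'inez-Zoroa \cite{CM}; see also \cite{ABC}, and \cite{O,LR} for the Navier--Stokes equations. From this line of work we take the idea of hiding very small seeds in the force. Self-replicating cascades appear in Tao \cite{Ta}, and resonant transfer to high frequencies in \cite{CKSTT}. Four-wave upconversion, adiabatic conversion and parametric autoresonance are ideas from physics \cite{MF,PA,KF}. The expansions are those of nonlinear geometric optics \cite{JMR}. No result of these papers is used in the proof.

The argument has three steps. In Section 2 we find the frequencies and the geometry of the cascade. In Section 3 we solve one interaction to all orders. In Section 4 we state the theorem precisely and assemble the solution. The appendix treats the ordinary differential equation which governs the interaction.

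\section{Resonant Waves}

Write $X=(t,x,y)$ and $\Xi=(\omega,k,\eta)$, and identify $\R^2$ with $\mathbb C$. Let $\Box=\pd_t\pd_x+\Delta_y$ and $P(\Xi)=\omega k+|\eta|^2-k^4$. If $u=\varphi_{xx}$, the left side of \eqref{KP} is $\pd_x\mathcal K(\varphi)$, where
\[
\mathcal K(\varphi)=\Box\varphi+\pd_x^4\varphi+\tfrac12\varphi_{xx}^2=-P(D)\varphi+\tfrac12\varphi_{xx}^2,\qquad D=-i\nabla .
\]
The zeros of $P$ with $k\neq0$, and their rays $\nabla P/k$, are
\[
\Xi(k,v)=(k^3-k|v|^2,k,kv),\qquad V(k,v)=(1,-3k^2-|v|^2,2v).
\]

Fix $\ell=11/10$ and $\mu=2/5$. We choose, in this order, a transcendental $\lambda<2$ close to $2$, a number $\gamma\in(0,1/20)$, and a small $\delta>0$. Set
\begin{gather*}
\varkappa=2-\lambda,\qquad \rho=\ell\lambda^{-3},\qquad S(t,x,y)=\rho\,(t,\lambda^2x,i\lambda y),\\
b=3(\lambda-1)^2+\delta^2,\qquad d=(\varkappa b/\lambda-\lambda^2\delta^2)^{1/2},\qquad v=d/(i\lambda-1).
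\end{gather*}
The pumps $1,2$, the signals $3\pm$ and the idlers $4\pm$ have frequencies
\begin{gather*}
\Xi_1=\Xi(1,v+\delta),\qquad\Xi_2=\Xi(1,v-\delta),\\
\Xi_{3\pm}=\Xi(\lambda,v+d\pm i\lambda\delta),\qquad
\Xi_{4\pm}=\Xi\big(\varkappa,v-\tfrac\lambda\varkappa(d\pm i\lambda\delta)\big).
\end{gather*}
We denote their parameters by $k_j,v_j$ and their rays by $V_j$. The choice of $d$ gives $\Xi_1+\Xi_2=\Xi_{3\pm}+\Xi_{4\pm}$. The choice of $v$ gives
\begin{equation}\label{self}
\Xi_{3+}\cdot X=\ell\,\Xi_1\cdot S^{-1}X,\qquad \Xi_{3-}\cdot X=\ell\,\Xi_2\cdot S^{-1}X .
\end{equation}
When only one quartet is considered we drop the sign and put $(\iota_1,\dots,\iota_4)=(1,1,-1,-1)$. With $A(\Xi)=k^2/P(\Xi)$, the cubic coefficients are
\begin{gather*}
g_{jj}=\tfrac12A(2\Xi_j),\qquad g_{jl}=A(\Xi_j+\Xi_l)+A(\Xi_j-\Xi_l)\quad(j\ne l),\\
\Theta=A(\Xi_1+\Xi_2)+A(\Xi_1-\Xi_3)+A(\Xi_2-\Xi_3).
\end{gather*}
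The section has three results.

\begin{lemma}\label{alg}
For all but countably many small $\delta$, the vectors $\Xi_1,\Xi_2,\Xi_{3+},\Xi_{3-}$ are independent over $\Z$, and the only zeros of $P$ in the group they generate are $0$ and the $\pm\Xi_j$. Moreover $\Theta<0$ and $\Theta=O(\delta^4)$.
\end{lemma}

\begin{lemma}\label{geo}
There are a point $X_0$ with $t=-1$ and a covector $\nu$, independent of $\delta$, with the following properties. Let $\zeta=\nu\cdot(X-X_0)$, $\Sigma=\{\zeta=0\}$ and $\sigma_j=\nu\cdot V_j/k_j$.
\begin{itemize}
\item[(a)] All $\sigma_j$ are positive, $\sigma_{1,2}=\mu\lambda^5\ell^{-3}+O(\delta)$ and $\sigma_{3\pm}=\lambda^{-1}+O(\delta)$. Also $\nu_t\nu_x+|\nu_y|^2>0$. For each quartet, with $\nu_0=\nu_x^2/(\nu_t\nu_x+|\nu_y|^2)$,
\[
G:=\sum_{j,l=1}^4\iota_j\iota_l\frac{g_{jl}+\nu_0}{\sigma_j\sigma_l}\le-\frac17 .
\]
\item[(b)] There is a closed parallelepiped $K\subset\Sigma$ about $X_0$, of diameter $O(\delta)$, with this property. The projections $K_\pm$ of $SK$ to $\Sigma$ along $V_{3\pm}$ lie in open parallelepipeds $O_\pm$ whose closures are disjoint and interior to $K$.
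\item[(c)] The tubes $S^m(\overline O_\pm+\R_+V_{j\pm})\cap\{t\le0\}$, $j=3,4$, $m\in\Z$, are compact and avoid the line $\{t=0,y=0\}$. Call them the signals and idlers of generation $m$, and call the signals of generation $m-1$ the pumps of generation $m$. Then the tubes through any point belong to the six waves of one generation, and include at most two of its signals and idlers.
\end{itemize}
\end{lemma}

\begin{lemma}\label{chirp}
For all but finitely many $\gamma$, and small $\delta$, there are real quadratic polynomials $Q_j$ and numbers $e_\pm>0$ such that $V_j\cdot\nabla Q_j=0$ and
\begin{gather*}
Q_{3+}=\ell^{2\gamma}Q_1\circ S^{-1},\qquad Q_{3-}=\ell^{2\gamma}Q_2\circ S^{-1},\\
Q_1+Q_2-Q_{3\pm}-Q_{4\pm}=-\tfrac12e_\pm\zeta^2 .
\end{gather*}
\end{lemma}

\emph{Remark:} For the planar equation the resonant four-wave coefficient vanishes, a known consequence of integrability \cite{ZS}. The inequality $\Theta\ne0$ uses the second transverse direction.

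\subsection{Proof of the algebraic properties}

\begin{proof}[Proof of Lemma \ref{alg}]
The map $(\omega,k,\eta)\mapsto(\omega+2v\cdot\eta-|v|^2k,k,\eta-kv)$ preserves $P$, so we may subtract $v$ from all $v_j$. Let $\Xi=n_1\Xi_1+n_2\Xi_2+n_+\Xi_{3+}+n_-\Xi_{3-}$, and put $r=n_1+n_2$, $r'=n_1-n_2$, $s=n_++n_-$, $s'=n_+-n_-$. Then
\[
k=r+s\lambda,\quad \omega=r(1-\delta^2)+s(\lambda^3-\varkappa b),\quad \eta=r'\delta+s\lambda d+is'\lambda^2\delta,
\]
and therefore
\begin{gather*}
P(\Xi)=P_0+2r's\lambda d\delta+\big(r'^2-r^2-2rs+(s'^2-s^2)\lambda^4\big)\delta^2,\\
P_0=(r+s\lambda)(r+s\lambda^3)-(r+s\lambda)^4-3rs(2-\lambda)(\lambda-1)^2 .
\end{gather*}
This is analytic in $\delta$, and $d$ is even in $\delta$. If it vanishes identically, each of the three terms does. As $\lambda$ is transcendental, the coefficients $s^2-s^4$ and $r^2-r^4-6rs$ of $\lambda^4$ and $\lambda^0$ in $P_0$ vanish, and $r's=0$, $s'^2=s^2$, $r'^2=r(r+2s)$. If $s=0$ this gives $0,\pm\Xi_1,\pm\Xi_2$. If $s=\pm1$ it gives $r'=0$ and $r\in\{0,-2s\}$, that is, the signals and idlers up to sign. Every other integer vector excludes countably many $\delta$.

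For $k,k'$ of either sign,
\[
P\big(\Xi(k,w)+\Xi(k',w')\big)=-kk'\big(3(k+k')^2+|w-w'|^2\big).
\]
Hence, with $w_{jl}=|v_j-v_l|^2$,
\begin{equation}\label{g}
g_{jj}=-\frac1{6k_j^2},\qquad g_{jl}=\frac{-4w_{jl}}{(3(k_j-k_l)^2+w_{jl})(3(k_j+k_l)^2+w_{jl})},
\end{equation}
and $A(\Xi_{1,2}-\Xi_3)=\frac12(\lambda-1)^2/(b\mp\lambda d\delta)$. Since $b^2-\lambda^2d^2\delta^2=(\lambda-1)^2b(3+\delta^2)+\lambda^4\delta^4$, we find
\[
\Theta=\Big(3+\delta^2+\frac{\lambda^4\delta^4}{(\lambda-1)^2b}\Big)^{-1}-(3+\delta^2)^{-1}.\qedhere
\]
\end{proof}

\subsection{Proof of the geometric properties}

At $\delta=0$ denote the rays of the pumps, signals and idlers by $V,V',V''$, and put $v''=v-\lambda d/\varkappa$. Then $SV=\rho V'$. As $\lambda\to2$ we have $|v|\sim d\sim\varkappa^{1/2}$ and $|v''|\sim\varkappa^{-1/2}$.

\begin{proof}[Proof of Lemma \ref{geo}]
(a) Define $X_0$ by $SX_0=X_0+(1-\rho)V'$. The eigenvalues of $S$ are $\rho,\rho\lambda^2,s,\bar s$, where $s=i\rho\lambda$. Expand
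\[
\frac{\mu-z^3}{\det(S-z)}=\frac{r_t}{\rho-z}+\frac{r_x}{\rho\lambda^2-z}+\frac{r_y}{s-z}+\frac{\bar r_y}{\bar s-z},
\]
and set $\nu\cdot X=r_tt+r_xx/V'_x+2\operatorname{Re}(r_yy/V'_y)$. Then
\begin{equation}\label{nu}
\nu\cdot(S-z)^{-1}V'=\frac{\mu-z^3}{\det(S-z)} .
\end{equation}
Taking $z\to\infty$ and $z=0$ gives $\nu\cdot V'=1$ and $\sigma:=\nu\cdot V=\mu\lambda^5\ell^{-3}>9$. Computing $r_x$ gives
\[
\nu_x=\sigma\,\frac{1-(\ell/\lambda)^3/\mu}{(3+|v|^2)(\lambda^4-1)}\in(0,\sigma/40).
\]
From $\nabla P=(k,\omega-4k^3,2\eta)$ and the resonance,
\[
\varkappa\,\nu\cdot V''=2\sigma-\lambda-24(\lambda-1)^2\nu_x>1,
\]
so $\sigma_4>\varkappa^{-2}$. As $\lambda\to2$, $\nu_t$ and $\nu_x$ stay bounded and $|\nu_y|\sim1/d$. Thus $\nu_t\nu_x+|\nu_y|^2\to\infty$ and $\nu_0\to0$. In \eqref{g}, as $\delta\to0$ and then $\lambda\to2$, we have $g_{12}\to-1/3$ and $g_{13},g_{23}\to0$, and the terms of $G$ with an index $4$ tend to zero. Hence $G\to-\sigma^{-2}-1/6$.

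(b) Let $\pi$ be the projection onto $\nu^\perp$ along $V'$, and let $L=\pi S$ on $\nu^\perp$. If $z^3=\mu$, the functional $\Lambda_z(X)=\nu\cdot(S-z)^{-1}X$ vanishes on $V'$ by \eqref{nu}, and $\Lambda_z\circ L=z\Lambda_z$ on $\nu^\perp$. Thus $L^3=\mu$.

We have $V_{3\pm}=V'\pm\delta W+O(\delta^2)$ with $W=(0,-2\lambda^2\operatorname{Re}v,2i\lambda)$. As $\lambda\to2$,
\[
d\,\Lambda_z(W)=\frac{r_y(i\lambda-1)}{s-z}+\frac{\overline{r_y(i\lambda-1)}}{\bar s-z}+O(d^2).
\]
For nonreal $z$ the two fractions have different moduli. For real $z$ their sum is
\[
-\operatorname{Re}\Big(\frac1{\rho s}\cdot\frac{z^2+zs+s^2}{\rho\lambda^2-s}\Big).
\]
The last numerator lies in the open first quadrant and its denominator in the open fourth. So their quotient is not real, and the sum is nonzero. Both statements hold at $\lambda=2$, hence $\Lambda_z(W)\ne0$ for the three roots.

Therefore $Z=-(1-\rho)\pi W$, $LZ$, $L^2Z$ form a basis of $\nu^\perp$. In the coordinates $X_0+\delta\sum c_jL^jZ$ on $\Sigma$, the map $S$ followed by projection along $V_{3\pm}$ is
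\[
(c_0,c_1,c_2)\mapsto(\mu c_2\pm1,c_0,c_1)+O(\delta).
\]
Take $K=\{|c_0|\le1.9,\ |c_1|\le1.95,\ |c_2|\le2\}$. The limiting images $\{0.2\le\pm c_0\le1.8,\ |c_1|\le1.9,\ |c_2|\le1.95\}$ are disjoint and interior to $K$. Let $O_\pm$ be slightly larger boxes, fixed in these coordinates.

(c) The tubes of generation $0$ lie within $O(\delta)$ of the segments $\mathcal L_0=X_0+[0,1]V'$ and $\mathcal L''_0=X_0+[0,1]V''$. Let $\mathcal L_m,\mathcal L_m''$ be the images under $S^m$. At $t=0$, the $y$-coordinate of $\mathcal L_0$ is $V_y'\rho(i\lambda-1)/(i\rho\lambda-1)\neq0$, and that of $\mathcal L_0''$ is large.

At $S^mX_0$ the segments $\mathcal L_m$ and $\mathcal L_m''$ branch off $\mathcal L_{m-1}$. The $x$-velocities of $\mathcal L_{m-1},\mathcal L_m,\mathcal L_m''$ are strictly decreasing. So, away from the branch points, the $\mathcal L_m$ are disjoint and $\mathcal L_m''$ misses $\mathcal L_j$ for $j\le m$. Segments of positive index lie in $t\ge-\rho$ and have $|y|\le2\rho\lambda|v''|+O(1)$. For these times $|y|\ge2(1-\rho)|v''|-O(1)$ on $\mathcal L''_0$. Hence the branch points are the only intersections. Each segment is compact and avoids the origin, so up to scaling only finitely many pairs are concerned. For small $\delta$, the tubes through a point thus belong to one generation.

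Finally, $O_+$ and $O_-$ are at distance $\sim\delta$. So the two signal tubes are disjoint for $\zeta\le c$, and so are the two idler tubes. A signal tube meets an idler tube of the same generation only where $\zeta=O(\delta)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{chirp}]
Take $Q_1,Q_2$ as unknowns, with $V_j\cdot\nabla Q_j=0$, and define $Q_{3\pm}$ as stated. Consider the affine functions $\Delta_\pm=V_{4\pm}\cdot\nabla(Q_1+Q_2-Q_{3\pm})$. They satisfy
\begin{equation}\label{sweep}
V_{3\pm}\cdot\nabla\Delta_\pm=\nabla^2(Q_1+Q_2)(V_{3\pm},V_{4\pm}).
\end{equation}
With $c=\ell^{-2\gamma}$, the linear map
\[
(Q_1,Q_2)\mapsto\big(c\Delta_+|_\Sigma,\ c\Delta_-|_\Sigma,\ \nabla^2(Q_1+Q_2)(V_{3+},V_{4+})\big)
\]
depends affinely on $c$. We claim it is onto when $\delta=c=0$. There $Q_j\circ S^{-1}$ is an arbitrary quadratic polynomial on $\R^4/\R V'$, so the first two components are arbitrary affine functions. Their kernel contains $(\Lambda^2,0)$ for every linear form $\Lambda$ vanishing on $V$ and $S^{-1}V''$. Vectors with $t=1$ in the span of these two have $y/2\in v+i\R$. So $V'$ and $V''$ are not in the span, and we can make $\Lambda(V')\Lambda(V'')\ne0$. This proves the claim.

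The map is therefore onto at $\delta=0$ for all but finitely many $c$, and then for small $\delta$, with a bounded right inverse. Choose a bounded preimage of $(0,0,-1)$. Then \eqref{sweep} equals $-1+O(\delta)$ for both signs, so $\Delta_\pm=-e_\pm(\nu\cdot V_{4\pm})\zeta$ with $e_\pm>0$. The last identity of the lemma now defines $Q_{4\pm}$.
\end{proof}

\section{Passage through Resonance}

All objects now depend on the generation $m$, and limits refer to $m\to\infty$. We use the coordinates $Y=S^{-m}X$, again written $(t,x,y)$, and set
\[
\hbar=\ell^{-m},\qquad h=\hbar^\gamma\e^{1/2},\qquad a=(\hbar/h)^{1/2},\qquad\xi=\zeta/h .
\]
Here $\e=\e_m$ satisfies $\e_{m+1}/\e_m\to1$ and $m\e_m\to0$. The latter convergence is chosen so slow that $1/\e$, and each of the countably many bounds $e^{o(1/\e)}$ in Lemma \ref{ode} of the appendix, is $h^{-o(1)}$. On the other hand $e^{-c/\e}=O(h^\infty)$ for every $c>0$. In these coordinates
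\begin{equation}\label{scaled}
u=\lambda^{2m}\hbar^2\varphi_{xx},\qquad \lambda^{-4m}\mathcal K(\varphi)=-P(\hbar D)\varphi+\tfrac12(\hbar^2\varphi_{xx})^2 .
\end{equation}
The phases are $\phi_j=\Xi_j\cdot Y/\hbar+\hbar^{-2\gamma}Q_j(Y)$. By \eqref{self} and Lemma \ref{chirp}, the signal phases of one generation are the pump phases of the next, and
\[
\Psi_\pm:=\phi_1+\phi_2-\phi_{3\pm}-\phi_{4\pm}=-\tfrac12e_\pm\e\xi^2 .
\]

Let $R$ be a nonnegative power of $1/h$. We write $\A_R$ for the families with $|\pd^\alpha w|\le h^{-o(1)}R^{|\alpha|}$ for every $\alpha$. Elements of $\A=\A_1$ are called \emph{tame}. A family is \emph{negligible} if all its derivatives are $O(h^\infty)$. Until Section 4.2, equations and uniqueness are understood modulo negligible families. An operator has \emph{order} $c$ if its values lie in $h^c\A_R$ and it turns differences in $h^b\A_R$ into differences in $h^{b+c}\A_R$. We use three facts, also for the variants of $\A_R$ introduced later.

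\begin{itemize}
\item[(F1)] A series with terms in $h^{b_n}\A_R$, $b_n\to\infty$, has an asymptotic sum. As in Borel's lemma, keep the $n$-th term only for $m\ge m_n$, with $m_n$ increasing fast enough.
\item[(F2)] If a map of $w_0+h^{b_0}\A_R$ into itself loses no power of $h$ on differences, and some iterate gains a fixed power, then it has a unique fixed point. To see this, apply (F1) to the increments of the iteration.
\item[(F3)] If $w\in h^b\A_R$ and $|w|\le h^{b'-o(1)}$, then $w\in h^{b'}\A_R$. This is interpolation between the sup norm and a high derivative.
\end{itemize}

\subsection{The envelope system and the outer system}

We look for
\begin{equation}\label{ansatz}
\varphi=(\hbar h)^{-1}N-a\sum_jk_j^{-2}\big(B_je^{i\phi_j}+\text{c.c.}\big)+\text{higher harmonics}.
\end{equation}
The higher harmonics have the remaining frequencies $\Xi$ of the group in Lemma \ref{alg}. Since $P(\Xi)\ne0$ for them, \eqref{scaled} determines them uniquely, by a Neumann series, as formal series of differential polynomials in $B_j,\bar B_j,N_{xx}$. To leading order, the coefficient of $e^{i(\phi_j+\phi_l)}$ in $\hbar^2\varphi_{xx}$ is $-a^2A(\Xi_j+\Xi_l)B_jB_l$, with a factor $\frac12$ if $j=l$, and likewise for differences. The frequencies $\Xi_j$ and $0$ then give the \emph{envelope system}
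\begin{equation}\label{env}
\begin{split}
-ihk_j^{-1}V_j\cdot\nabla B_j&=\Big(\sum_lg_{jl}|B_l|^2-N_{xx}\Big)B_j+\mathcal C_j+\mathcal R_j,\\
\Box N&=-\sum_l|B_l|^2+\mathcal R_0 .
\end{split}
\end{equation}
The $\mathcal C_j$ are the resonant cubic terms, and they have real coefficients. For a single quartet,
\[
\mathcal C_1=\Theta\bar B_2B_3B_4e^{-i\Psi},\qquad\mathcal C_3=\Theta B_1B_2\bar B_4e^{i\Psi},
\]
and symmetrically for $2$ and $4$.

In \eqref{scaled} each $B_j$ carries a factor $a$, each $N_{xx}$ a factor $a^2$, and each derivative a factor $\hbar\le h^{19}$. In all our uses a derivative of $B_je^{i\hbar^{-2\gamma}Q_j}$ or of $N_{xx}$ costs at most $h^{-2}$. So the series $\mathcal R_j$ are summable by (F1) and have order $10$. A solution of \eqref{env} then yields a real $\varphi$ with $\mathcal K(\varphi)$ negligible.

Define the charge of a monomial by counting, for each $l$, its factors $B_l$ minus its factors $\bar B_l$. Let $\mathbf 1_j$ be the charge of $B_j$, with $\mathbf 1_0=0$, and let $\mathbf r_\pm$ be that of $B_1B_2\bar B_{3\pm}\bar B_{4\pm}$. By Lemma \ref{alg}, every monomial in the $j$-th equation has charge
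\begin{equation}\label{charge}
\mathbf 1_j+l_+\mathbf r_++l_-\mathbf r_-,\qquad l_\pm\in\Z,
\end{equation}
and carries the factor $e^{i(l_+\Psi_++l_-\Psi_-)}$.

Away from $\Sigma$ these oscillations can be eliminated too. Suppose that at most two of the signals and idlers are present, and that $\xi\ge h^{-\kappa}$, $\kappa>0$, if any is. To each wave present attach
\[
\beta_j=\exp(q_j/2+i\chi_j/h),
\]
and put $\beta_j=0$ for the others. We seek $B_j=\beta_j+\cdots$ and $N=M+\cdots$, where the dots are terms whose charge in the $\beta$'s is \eqref{charge} with $(l_+,l_-)\neq0$. Only one of $l_\pm$, say $l$, can be nonzero, since otherwise three signals or idlers would be present. On such a term, $-ihk_j^{-1}V_j\cdot\nabla$ acts to leading order as multiplication by $-l\sigma_je\e\xi$, and $h^2\Box$ as a nonzero multiple of $(\e\xi)^2$. So these terms are determined uniquely by a second Neumann series, in $\xi^{-1}$ and $h$. Up to factors $h^{-o(1)}$,
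\begin{equation}\label{rec}
B_j=\beta_j+O(\xi^{-1}),\qquad N=M+O(h^2\xi^{-3}),\qquad \nabla N=\nabla M+O(h\xi^{-2}).
\end{equation}

The terms with $l_\pm=0$ remain. In the $j$-th equation each is $\beta_j$ times a product of factors $|\beta_l|^2$, logarithmic derivatives, and derivatives of $M_{xx}$. Those of size $\xi^{-1}$ arise by inserting the first correction in \eqref{rec} into $\mathcal C_j$. They contain no derivatives and have real coefficients. Dividing by $\beta_j$ and taking imaginary and real parts, we obtain the \emph{outer system}
\begin{equation}\label{outer}
\begin{split}
V_j\cdot\nabla q_j&=h^{-1}\mathcal U^{(2)}_j,\\
k_j^{-1}V_j\cdot\nabla\chi_j&=\sum_lg_{jl}e^{q_l}-M_{xx}+\mathcal U^{(1)}_j,\\
\Box M&=-\sum_le^{q_l}+\mathcal U_0^{(1)} .
\end{split}
\end{equation}
Each $\mathcal U^{(r)}$ is an asymptotic series of polynomials in $e^{q_l}$ and $(h\nabla)^\alpha(h\nabla q_l,\nabla\chi_l,M_{xx})$. Its coefficients are $O(\xi^{-r})$ or $O(h^{10})$, up to powers of $\e$. A term of the $j$-th equation which involves another wave $l$ has the factor $e^{q_l}$. We say that a solution of \eqref{outer} \emph{generates} the solution \eqref{rec} of \eqref{env}.

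If at most two waves are present, no negative powers of $\xi$ occur. Since the eliminations are unique, two signals obey the same equations whether they are regarded in generation $m$ or as pumps in generation $m+1$.

Now fix one quartet. Use coordinates $(\zeta,z)$, where $z\in O$ is the projection to $\Sigma$ along $V_3$. Then
\begin{equation}\label{mean}
N_{xx}=\nu_0\Box N+\mathcal D_1N_\zeta+\mathcal D_2N,
\end{equation}
where $\mathcal D_r$ is a differential operator of order $r$ in $z$. There is a similar formula for $N_{\zeta\zeta}$. Put $\zeta_1=h^{1/3}$, and let $\A'_R$ be the class with $|\pd_\xi^k\pd_z^\alpha w|\le h^{-o(1)}R^{|\alpha|}$.

\begin{lemma}\label{cauchy}
Let $h^{-\kappa}\le\xi_1\le h^{-2/3}$ and $R\le h^{-1/100}$. On $\xi=\xi_1$ prescribe $q_j\in\A_R$, bounded above, and $\chi_j,M,M_\zeta\in\A+h^{1/2}\A_R$. Then \eqref{outer} has a unique solution for $\xi_1\le\xi\le2h^{-2/3}$ with
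\[
q_j-q_j|_{\xi_1}\in\xi_1^{-1}\A_R',\qquad \pd_\zeta\chi_j,\ M_{\zeta\zeta}\in\A'_R .
\]
The arguments of the $\mathcal U^{(r)}$ depend on the data $(q_j,\chi_j/h,M/h,M_\zeta/h)$ without loss of a power of $h$. With the pumps alone, the same holds for $|\zeta|\le2\zeta_1$, and $q_j$ varies by $O(h^9)$.
\end{lemma}

\begin{proof}
Take $q$ and $(\pd_\zeta\chi,M_{\zeta\zeta})$ as unknowns, and recover $\chi,M,M_\zeta$ by integration. Integration in $\zeta$ gains $h^{1/3}$, which outweighs two $z$-derivatives. The integrated equation for $q$ gains a power of $h$, because $\int_{\xi_1}^\infty\xi^{-2}d\xi=\xi_1^{-1}$. By \eqref{mean}, the other equations express $(\pd_\zeta\chi,M_{\zeta\zeta})$ through $q$ and the data, up to terms of positive order. Apply (F2).
\end{proof}

\subsection{Transmission across the hyperplane}

The quantity $\sigma_j|B_j|^2$ is the \emph{flux} of wave $j$. Put
\[
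\mathfrak c=\ell^{2+\gamma}/(\mu\lambda^2)\in(0.75,0.77).
\]
Passing to generation $m+1$ multiplies $|B|^2$ by $\lambda^{-4}\ell^{1-\gamma}(1+o(1))$. So, by Lemma \ref{geo}(a),
\begin{equation}\label{flux}
\text{a signal of flux $p$ becomes a pump of flux }(1+O(\delta)+o(1))\,p/\mathfrak c .
\end{equation}

We use Lemma \ref{ode} with $\vartheta=2|\Theta|/(|G|\sqrt{\sigma_1\sigma_2\sigma_3\sigma_4})=O(\delta^4)$, and with $e\e/G^2$ in place of $\e$. Let $I^0\in[0.99,1.01]^2$ be given; it may depend on $m$. By part (ii) of that lemma and the mean value theorem, there is $q^0$ with
\[
|e^{q^0}/\mathfrak c-1|\le0.005,\qquad \pd_{q_*}q_\infty(q^0,I^0)\ge\tfrac12 .
\]
Set $p^0=\exp q_\infty(q^0,I^0)$. By the implicit function theorem, $q^0$ extends to a tame function $q^0(I)$ with $\exp q_\infty(q^0(I),I)=p^0$. It is defined for $|I-I^0|\le h^c$, for any fixed $c>0$. Choose $\psi_1\in C_0^\infty(O;[0,1])$ equal to $1$ on $K_\pm$, and put
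\[
q_*(z,I)=\psi_1(z)q^0(I)-(1-\psi_1(z))/\e,\qquad p(z,I)=\exp q_\infty(q_*(z,I),I).
\]
Then $\log p$ is tame, $p=p^0$ on $K_\pm$, and $p$ is negligible where $\psi_1=0$.

\begin{prop}\label{trans}
Let $D^-=(q_1,q_2,\chi_1,\chi_2,M,M_\zeta)$ be tame data on $\zeta=\zeta_1$, with $I_j:=\sigma_je^{q_j}\in I_j^0+h^c\A$ for some $c>0$. There are tame data $D^+$ for all four waves on $\zeta=\zeta_1$, and a solution of \eqref{env} on $|\zeta|\le2\zeta_1$, with the following properties.
\begin{itemize}
\item[(a)] For $\zeta\le-\zeta_1$, and also off the support of $\psi_1$, the solution is generated by the outer solution with data $D^-$. For $\zeta\ge\zeta_1$ it is generated by the outer solution with data $D^+$.
\item[(b)] Up to an operator of some fixed order $c_0>0$ applied to $D^-$, the data $D^+$ are as follows. The fluxes are $I_1-p,\ I_2-p,\ p,\ p$, with $p=p(z,I)$. The functions $\chi_1,\chi_2,M,M_\zeta$ are unchanged, $\chi_3=0$ and $\chi_4=\chi_1+\chi_2$.
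\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: inner variables.} Call the outer solution with data $D^-$ the unseeded solution. Let $\chi_1^0,\chi_2^0,M^0,M^1$ be the values of its $\chi_1,\chi_2,M,M_\zeta$ at $\zeta=0$. Put $\chi_3^0=0$ and $\chi_4^0=\chi_1^0+\chi_2^0$. Write
\begin{gather*}
B_j=(p_j/\sigma_j)^{1/2}e^{i\chi_j^0/h+i\alpha_j},\qquad p_j=e^{r_j},\qquad \theta=-\Psi-\textstyle\sum\iota_j\alpha_j,\\
N=M^0+hn_0,\qquad N_\zeta=M^1+hn_1 .
\end{gather*}
By \eqref{mean}, the system \eqref{env} for $w=(r,\alpha,n_0,n_1)$ becomes
\begin{equation}\label{inner}
\begin{split}
\pd_\xi\Big(\alpha_j-\frac i2r_j\Big)&=\Omega_j(z)+\sum_l\frac{g_{jl}+\nu_0}{\sigma_j\sigma_l}p_l-\frac{|G|\vartheta}2\frac{\sqrt{p_1p_2p_3p_4}}{p_j}e^{i\iota_j\theta}+\mathcal P_j,\\
\pd_\xi(n_0,n_1)&=\Omega(z,p_1,\dots,p_4)+\mathcal P_0 .
\end{split}
\end{equation}
Here the $\Omega_j$ are real and tame, and $\Omega$ is affine in the fluxes with tame coefficients. The perturbation $\mathcal P$ consists of $h$ times linear terms with at most two $z$-derivatives, together with multiples of $\mathcal R_0$ and $\mathcal R_j/B_j$.

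We work where $r_1,r_2,r_3-r_4$ are bounded and $r_3$ is bounded above. By \eqref{charge}, every term of $\mathcal R_3$ and $\mathcal R_4$ contains a signal or idler factor, so the division by $B_j$ is harmless. Thus $\mathcal P$ has order $1/2$ whenever $|w|$, and the cost of a derivative in $(\xi,z)$, are at most $h^{-1/100}$.

\emph{Step 2: the inner solution.} For $\mathcal P=0$ the quantities $p_1+p_3$, $p_2+p_3$, $p_3-p_4$ are conserved. Give them the values $I_1,I_2,0$. Then $(p_3,\theta)$ solves the system \eqref{ODE} of the appendix in the time $\tau=|G|(\xi-\xi_0(z))$, where the tame shift $\xi_0$ absorbs the constant terms of $\pd_\xi\theta$. Take the solution with parameter $q_*(z,I)$, and find $\alpha,n_0,n_1$ by integration. At $\tau=0$ we take $\alpha_1,\alpha_2,n_0,n_1$ from the unseeded solution, put $\alpha_3=0$, and choose $\alpha_4$ so that $\theta=-\pi/2$. Call the result $W$.

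Let $R=h^{-\kappa}$, and consider $\tau\ge0$, $\xi\le2R$. We solve \eqref{inner} under the following conditions. At $\tau=0$, $r_1$ and $r_2$ agree with the unseeded solution, while $r_3-r_4,\alpha,n_0,n_1$ agree with $W$. At $\tau=\tau_*$, $r_3$ agrees with $W$.

The linearization of this problem at $W$ has an inverse of norm $h^{-o(1)}R^C$ on $L^\infty$. Indeed, the variations of the three conserved quantities are integrals of the source, with initial values known up to a negligible multiple of the unknown. By Lemma \ref{ode}(i) this also controls the variation of $r_3-r_4$. Lemma \ref{ode}(iii) then controls $(r_3,\theta)$, and the rest follows by integration. The same bound holds for the forward Cauchy problem from any time after $\tau_*$.

Differentiate the linear problem and use Lemma \ref{ode}(iv). It follows that the inverse maps $\A_{R'}$ into $R^C\A_{R'}$ whenever $R'\ge R^C$, with $C$ independent of $\kappa$. Fix $\kappa_0$ so small that all powers $R^C$ in this proof are below $h^{-1/100}$ for $\kappa\le\kappa_0$. By (F2) there is a unique solution $w\in W+h^{1/3}\A_{R^C}$. By uniqueness, the solutions for different $\kappa$ agree on their common domain.

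By Lemma \ref{ode}(i), $p_3$ and $p_4$ are negligible for $\tau\le1$, and for all $\tau$ where $\psi_1=0$. There the other components solve the system for the pumps alone, whose unperturbed part is triangular. By (F2) they agree with the unseeded solution. We cut off $B_3,B_4$ in $0\le\tau\le1$ and continue by the unseeded solution for $\tau\le0$.

\emph{Step 3: matching.} We seek outer data on $\xi=R$ which generate the values of $B_j,N,N_\zeta$ just found. Read off provisional data from $\beta_j=B_j$, $M=N$, $M_\zeta=N_\zeta$. They are admissible in Lemma \ref{cauchy}, with cost $R^C$. Perturb $(q_j,\chi_j/h,M/h,M_\zeta/h)$ by elements of $R^{-1}\A_{R^C}$. By \eqref{charge}, \eqref{rec} and Lemma \ref{cauchy}, the corrections
\[
\log(B_j/\beta_j),\qquad(N-M)/h,\qquad(N_\zeta-M_\zeta)/h
\]
are operators of order $\kappa$ in this perturbation. So (F2) gives unique matching data. Let $\mathcal O_\kappa$ be the resulting outer solution on $R\le\xi\le2h^{-2/3}$.

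\emph{Step 4: independence of $\kappa$.} Let $R_0=h^{-\kappa_0}$ and $\mathcal B=\A_{h^{-1/100}}$. On $R\le\xi\le2R_0$ compare the inner solution with the one generated by $\mathcal O_\kappa$. Both solve \eqref{inner} with the same data at $\xi=R$, and their difference lies in $h^b\mathcal B$ with $b=-1/100$. For any such $b\ge-1/100$, the two values of $\mathcal P$ differ by $O(h^{b+1/2-o(1)})$. The forward linear estimate and a continuity argument bound the difference of the solutions by $h^{b+1/3}$. By (F3) it lies in $h^{b+1/3}\mathcal B$. Repeating, we see that it is negligible.

So the inner and outer solutions can be glued. Uniqueness of the matching at $R_0$ gives $\mathcal O_\kappa=\mathcal O_{\kappa_0}$ for $\xi\ge R_0$. Let $D^+$ be their data at $\zeta_1$. This proves (a). Since $D^+\in\A_{h^{-C\kappa}}$ for every small $\kappa$, it is tame.

\emph{Step 5: proof of (b).} Let $\mathcal E(D^-)$ be $D^+$ minus the stated data. By Lemma \ref{ode}(ii), \eqref{rec} and Lemma \ref{cauchy}, we have $|\mathcal E|\le h^{\kappa_0-o(1)}$. So $\mathcal E\in h^{\kappa_0}\A$ by (F3). Put $c_0=\kappa_0/2$, and let two inputs differ by $D'\in h^b\A$. If $b\le c_0$ there is nothing more to prove. Otherwise repeat the construction for $D^-+\varsigma h^{c_0-b}D'$, treating $\varsigma\in[0,1]$ as an extra variable $z$. Then $\pd_\varsigma\mathcal E\in h^{2c_0}\A$. Integrating up to $\varsigma=h^{b-c_0}$ shows that the two values of $\mathcal E$ differ by an element of $h^{b+c_0}\A$.
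\end{proof}

\section{Blow-up}

Our main result is the following.

\begin{theorem}\label{main}
For every $T>0$ there are real functions $u$ and $f$, with
\[
u,\ \pd_x^{-1}u\in C^\infty([0,T);H^\infty(\R^3)),\qquad f,\ \pd_x^{-1}f\in C^\infty([0,T];H^\infty(\R^3)),
\]
which vanish near $t=0$, solve \eqref{KP}, and satisfy
\[
\lim_{t\to T}(T-t)^{2/3}\|u(t)\|_{L^\infty}=\infty,\qquad\lim_{t\to T}\|u(t)\|_{H^{1/2}_xL^2_y}=\infty .
\]
\end{theorem}

\emph{Remark:} The $L^2$ norm of $u$ stays bounded, by the $L^2$ identity. The same identity for a difference gives uniqueness in $C_tH^3$. So \eqref{KP}, with this force and $u_0=0$, has no solution in $C([0,T];H^3)$.

We place the singularity at the origin and work in $t\le0$. The operator $\Box$ is the wave operator of $\R^{1+3}$ in null coordinates. Its retarded fundamental solution $E$ is a locally finite measure supported in
\[
\Gamma=\{t\ge0,\ x\le0,\ |y|^2\le-4tx\}.
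\]
The mean field therefore carries singularities along the half-line $\mathfrak L=\{t=0,\ y=0,\ x\le0\}$, which needs separate treatment. Define $\varpi>1$ by $(\rho\lambda^2)^\varpi=\rho$, and let
\[
\mathfrak B_\epsilon=\{x\le0,\ -\epsilon|x|^\varpi\le t\le0,\ |y|^2\le\epsilon|x|^{1+\varpi}\}.
\]
These sets are $S$-invariant, and $\mathfrak B:=(\mathfrak B_\epsilon+\Gamma)\cap\{t\le0\}\subset\mathfrak B_{9\epsilon}$. By Lemma \ref{geo}(c) we can fix $\epsilon$ so that $\mathfrak B_{10\epsilon}$ meets no tube. Let $\psi$ be $S$-invariant, smooth off the origin, supported in $\mathfrak B_\epsilon$ and equal to $1$ on $\mathfrak B_{\epsilon/2}$. Write $\mathcal N(\varphi)=\pd_x^4\varphi+\frac12\varphi_{xx}^2$.

\subsection{Construction of the cascade}

Choose $\psi_2\in C_0^\infty(O_\pm)$ equal to $1$ near the support of $\psi_1$, and let $K'_\pm$ be its support. Let $\X$ be the class of families, on a tube or on $\{t\le0\}\setminus\mathfrak L$, with two properties. They are tame on compact sets which avoid all the sets $S^jK'_\pm$. Near $S^jK_\pm'$ they belong to $\A'_1$ on each side of $\zeta=\zeta_1$, in the coordinates of generation $m+j$.

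The mean potential is a single function $\Phi$ near the origin, and $M=\hbar h\,\Phi\circ S^m$. Sources for $\Box$ are likewise single functions, normalized in the corresponding way.

\begin{lemma}\label{wave}
There is a linear operator with the following property for every $b$. Let $F\in h^b\X$ vanish on $\mathfrak B_{\epsilon/2}$, and let $J_0,J_1\in h^b\A$ be supported in $K'_\pm$. The operator gives $M$ with $M,\nabla M,\nabla^2M\in h^b\X$ and $\Box M=F$ off the interfaces $\zeta=\zeta_1$, across which $M$ and $M_\zeta$ jump by $J_0$ and $J_1$.
\end{lemma}

\begin{proof}
Subtracting $\mathbf 1_{\zeta>\zeta_1}(J_0+(\zeta-\zeta_1)J_1)$, cut off in $\zeta$, removes the jumps. Use an $S$-invariant partition of unity to split the source into pieces $F_j$, supported in $S^j$ of a fixed compact set which avoids the origin. Let $\Phi_j=E*F_j$.

Work in the coordinates of generation $j$. We may split $F_j$ further, so that each part meets at most one interface. Tangential derivatives commute with $E*$, and $E$ is a measure, so they are bounded. The interface is noncharacteristic, so the equation then bounds the normal derivatives. It also gives tameness wherever the source is tame. Thus $\Phi_j\circ S^j$ obeys the required estimates on compact sets, including a neighbourhood of the origin, with size $\varrho^je^{o(j)}$, where $\varrho=\ell^{1+\gamma-\gamma b}$.

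Fix a linear functional on all sequences which extends the summation of absolutely convergent series. Apply it to $(\pd^\alpha\Phi_j(0))_j$ to get numbers $c_\alpha$. Choose $\Phi^\circ\in C_0^\infty$ with $\pd^\alpha\Phi^\circ(0)=c_\alpha$. Each $\Box\Phi_j$ vanishes near $0$, so $\Box\Phi^\circ$ vanishes to infinite order there. Set
\begin{equation}\label{Phi}
\Phi=\sum_j\Phi_j-\Phi^\circ .
\end{equation}
Modulo negligible functions, this is linear in the source and does not depend on finitely many of its pieces.

We estimate $\Phi\circ S^m$ on a compact set which avoids $\mathfrak L$. Terms with $j>m+C$ vanish there, by the support of $E$. Terms with $|j-m|\le C$ were estimated above. Expand the other terms, and $\Phi^\circ$, at the origin to an order $n$ with $(\rho\lambda^2)^n<\varrho$. The remainders sum to $O(\varrho^me^{o(m)})$. Under $S$ the monomial $X^\alpha$ scales by $w_\alpha=\rho^{\alpha_t}(\rho\lambda^2)^{\alpha_x}(\rho\lambda)^{|\alpha_y|}$, up to rotation. It contributes
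\[
w_\alpha^m\Big|\sum_{j<m-C}\pd^\alpha\Phi_j(0)-c_\alpha\Big|,\qquad\text{where }|\pd^\alpha\Phi_j(0)|\le(\varrho/w_\alpha)^je^{o(j)}.
\]
If $w_\alpha\le\varrho$, this is $O(\varrho^me^{o(m)})$ directly. If $w_\alpha>\varrho$, the series converges to $c_\alpha$, and its tail gives the same bound.
\end{proof}

Choose the constants of Section 3.2 inductively. Start from $I^0=(1,1)$ in a late generation. Given $I^0$, obtain $p^0_\pm$ for the two quartets, and let the next $I^0$ be the corresponding pump fluxes. By \eqref{flux} they again lie in $[0.99,1.01]$.

We now solve \eqref{outer} for all late generations at once. The unknowns are $M$, and the functions $q,\chi$ on each tube, the tube being started at $\zeta=\zeta_1$. We make two modifications. First, terms containing $e^{q_l}$ are multiplied by $\psi_2$, transported along tube $l$. This is a negligible change. Second, the terms $-\hbar^2\pd_x^4M-\frac12a^2M_{xx}^2$ of $\mathcal U_0^{(1)}$, which are the only ones involving no wave, are multiplied by $1-\psi$.

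On each interface let $D^-$ be the traces from $\zeta<\zeta_1$. We require the pumps, $M$ and $M_\zeta$ to jump by $\psi_2(D^+-D^-)$. The signal and the idler start from their components of $D^+$.

Let $\bar q$ be constant along rays between interfaces, with the values in Proposition \ref{trans}(b) for $I=I^0$. Consider the set
\[
q\in\bar q+h^{c_0}\X,\qquad\chi,\nabla\chi,M,\nabla M,\nabla^2M\in\X .
\]
Evaluate the right sides of \eqref{outer} and the interface conditions on an element of this set. Solve the resulting linear problems by integration along rays and by Lemma \ref{wave}. Negative powers of $\xi$ occur only where $\xi\ge h^{-2/3}$. So $h^{-1}\mathcal U^{(2)}$ and $\mathcal U^{(1)}$ have order $1/3$. The set is therefore mapped into itself.

Order the unknowns as follows:
\begin{enumerate}
\item $q$ on the signal rays issuing from $K_\pm$, up to the next interface;
\item all other values of $q$;
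\item $M$;
\item $\chi$ on the signal tubes;
\item $\chi$ on the idler tubes.
\end{enumerate}
Up to operators of order $c_0$, the first group is constant, because $p(z,I)=p^0$ on $K_\pm$. By Lemma \ref{geo}(b), all rays arriving at the next sets $O_\pm$ belong to the first group. So, up to order $c_0$, each later group depends only on the preceding ones, without loss. The fifth iterate of the map gains $h^{c_0}$, and (F2) gives a fixed point. (In (F1), increments of $\Phi$ are restricted to late generations by smooth cutoffs near the origin.) Applying Lemma \ref{wave} once more, we may assume that $\Phi$ has exactly the form \eqref{Phi}, with the explicit jump terms included in the $\Phi_j$.

This outer solution generates a solution of \eqref{env}, using Lemma \ref{geo}(c). Over $O_\pm$, for $|\zeta|\le2\zeta_1$, we replace it by the solution of Proposition \ref{trans}. By uniqueness in Lemma \ref{cauchy}, the two agree for $\zeta_1\le|\zeta|\le2\zeta_1$ and near the lateral boundary, so they can be glued. Summing \eqref{ansatz} by (F1), we obtain a real $\varphi$ near the origin. It is smooth off $\mathfrak L$ and equals $\Phi$ on $\mathfrak B_{9\epsilon}$.

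The function $\mathcal K(\varphi)-\psi\mathcal N(\Phi)$ is negligible off $\mathfrak B_{\epsilon/4}$, and equals $-\Box\Phi^\circ$ on $\mathfrak B_{\epsilon/2}$. Since $h$ is a positive power of the scale, up to $e^{o(m)}$, we conclude that
\begin{equation}\label{flat}
\mathcal K(\varphi)-\psi\mathcal N(\Phi)\ \text{ is smooth up to $t=0$ near the origin.}
\end{equation}

\subsection{Proof of the theorem}

\emph{Step 1: extension to $\R^3$.} Let $\psi_0\in C_0^\infty$ have small support and equal $1$ near the origin. For a compact set $Z$, the part of $(Z+\Gamma)\cap\{t\le0\}$ outside $\mathfrak B_{\epsilon/4}$ is bounded. So for large $j_1$, the function $\Phi^\sharp=\sum_{j\ge j_1}\Phi_j$ is supported in $\mathfrak B_{\epsilon/4}$ wherever $\psi_0\ne1$. Replace $\varphi$ by $\Phi^\sharp+\psi_0(\varphi-\Phi^\sharp)$. On $\mathfrak B_{9\epsilon}$ we now have $\varphi=\Phi^\flat+\Phi^\sharp$ with $\Phi^\flat\in C_0^\infty$. By \eqref{flat},
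\[
\mathcal K(\varphi)-\psi\mathcal N(\Phi^\flat+\Phi^\sharp)\in C_0^\infty(\{t\le0\}).
\]
It remains to cancel the second term by corrections supported in $\mathfrak B$. They will not meet any wave packet.

Let $\|\cdot\|_k$ be the space-time $H^k$ norm on $t<0$, and let
\[
\mathcal Ig=\int_{-\infty}^te^{-(t-t')\pd_x^{-1}\Delta_y}g(t')\,dt'=\pd_xE*g .
\]
On functions supported in $t\ge-C$, this operator is bounded for each $\|\cdot\|_k$, and it preserves support in $\mathfrak B$.

Only the values of $\Phi_j$ on $\mathfrak B$ matter below, so we cut $\Phi_j$ off near its interfaces. It is then $E*$ of a tame, compactly supported source. Use the coordinates of generation $j$, dividing $u$ by $\lambda^{2j}a^2$ and $\mathcal K$ by $\lambda^{4j}a^2$. Let $w_j$ and $w_{\le j}$ denote, in these units, the second $x$-derivatives of $\Phi_j$ and of $\Phi_{\le j}=\Phi^\flat+\sum_{j_1\le i\le j}\Phi_i$. Then $w_j$ is supported in $t\ge-C$, and $\|w_j\|_k\le h^{-o(1)}$. Passing from generation $i<j$ to generation $j$ composes with the contraction $S^{j-i}$ and multiplies by $O(2^{i-j})$. Hence $w_{\le j}$ is tame on the whole half-space.

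Let $\upsilon(x)$ be smooth, equal to $1$ for $x\le-2$ and to $0$ for $x\ge-1$. Put $\psi^j=\psi\cdot\upsilon\circ S^{-j}$. Up to a $C_0^\infty$ function, $\psi\mathcal N(\Phi^\flat+\Phi^\sharp)$ is for $t<0$ the sum of the terms
\[
\mathfrak e_j=\psi^j\mathcal N(\Phi_{\le j})-\psi^{j-1}\mathcal N(\Phi_{\le j-1}).
\]
In the units of generation $j$, $\mathfrak e_j$ is supported in $\mathfrak B\cap\{t\ge-C\}$. Also $\|\mathfrak e_j\|_k\le C_k\hbar^{0.9}$, because $\mathcal N$ becomes $\hbar^2w_{xx}+\frac12a^2w^2$ and $\psi^j-\psi^{j-1}$ has fixed compact support.

\emph{Step 2: the corrections.} Let $\Pi$ be the Fourier multiplier
\[
\Pi=\big(1-e^{-1/\sqrt z}\big)^6,\qquad z=-\hbar^{1/4}\pd_x .
\]
This function of $z$ is bounded and analytic for $\operatorname{Re}z>0$. It is $1+O(z^\infty)$ at $0$ and $O(|z|^{-3})$ at infinity. By the Paley--Wiener theorem, $\Pi$ moves supports only to the left, so it preserves support in $\mathfrak B$. It preserves real functions, and $\pd_x^r\Pi$ has norm $O(\hbar^{-r/4})$ for $r\le3$.

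We define corrections $n_j$ inductively, with $n_j=0$ below a large index. Let $n_{<j}$ be the sum of the earlier ones, in the units of generation $j$, and put
\[
\mathfrak g(n)=\mathfrak e_j+a^2w_jn_{<j}+\hbar^2n_{xx}+a^2\big(w_{\le j}+n_{<j}+\tfrac12n\big)n .
\]
Set $n^0=0$, $n^{r+1}=-\pd_x\Pi\mathcal I\mathfrak g(n^r)$, and $n_j=n^j$. All these functions are in $H^\infty$ and are supported in $\mathfrak B\cap\{t\ge-C\}$.

Fix $k_0\ge3$ with $(\rho\lambda^2)^{2k_0}\le\det S$. For $k\ge k_0$, composition with $S$ does not increase the $\dot H^k$ norm. Suppose that $n^r$ and the earlier $n_i$, each in its own units, have $\|\cdot\|_{k_0}\le1$. Moser's product inequality then gives, for $k\ge k_0$ and $j\ge j(k)$,
\[
\|n^{r+1}\|_k\le\hbar^{1/2}\Big(1+\|n^r\|_k+\max_{i<j}\|n_i\|_k\Big).
\]
The iteration also contracts $\|\cdot\|_{k_0}$ by $\hbar^{1/2}$. So the assumption propagates, and for each $k$ all $\|n^r\|_k$ are bounded uniformly in $j$. By interpolation, $\|n^j-n^{j-1}\|_k=O(\hbar^\infty)$ for every $k$. Since the symbol of $1-\Pi$ vanishes to infinite order,
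\begin{equation}\label{last}
\|\mathfrak g(n^j)-\Pi\mathfrak g(n^{j-1})\|_k=O(\hbar^\infty)\qquad\text{for every }k .
\end{equation}

Return to the original variables and define
\[
u=\varphi_{xx}+\sum_j\lambda^{2j}a_j^2\,n_j\circ S^{-j}.
\]
For $t\le t_1<0$ only finitely many generations contribute. So $u$ and $\pd_x^{-1}u$ are smooth for $t<0$ with values in $H^\infty$. We have $(\pd_t+\pd_x^{-1}\Delta_y)n_j=-\pd_x\Pi\mathfrak g(n^{j-1})$. Each new dispersive or quadratic term occurs in exactly one $\mathfrak g(n^j)$. Hence $u$ solves \eqref{KP} with $f=\pd_xg$, where $g$ is an $H^\infty$ function plus the sum of the rescaled functions in \eqref{last}. Rescaling costs a power of $\hbar$ for each $k$, so $g\in H^\infty(\{t<0\})$. If the support of $\psi_0$ is small and $j_1$ is large, then $u$ and $f$ vanish for $t\le-T/2$.

\emph{Step 3: growth.} Given a small $t<0$, choose $m$ with $\rho^{-m}t\in[-\rho^2,-\rho^3]$. In generation $m$, this time slice of the rays of $3+$ issuing from $K_+$ contains a ball of fixed radius. On it $|\beta_{3+}|\sim1$, because the next interaction removes at most $0.8$ from a flux close to $1$. Only the waves $3\pm$ can be present there, and
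\[
u=\lambda^{2m}a\Big(\sum_\pm\beta_{3\pm}e^{i\phi_{3\pm}}+\text{c.c.}+O(h)\Big).
\]
Test $u$ against $\beta_{3+}e^{i\phi_{3+}}$ times a nonnegative bump function on the ball. By nonstationary phase, the pairing in the variables $Y$ is $\gtrsim\lambda^{2m}a$. Since $a\ge\ell^{-m/2}$ and $|t|\sim\ell^m\lambda^{-3m}$,
\[
|t|^{2/3}\|u(t)\|_{L^\infty}\gtrsim\ell^{m/6}\to\infty .
\]
In the original variables the test function has $x$-frequency $\sim\lambda^m$, up to a negligible error, and the spatial Jacobian is $(\ell^3\lambda^{-5})^m$. By duality,
\[
\|u(t)\|^2_{H_x^{1/2}L_y^2}\gtrsim\lambda^m\cdot\lambda^{4m}a^2\cdot(\ell^3\lambda^{-5})^m\ge\ell^{2m}\to\infty .
\]
A translation in time completes the proof of Theorem \ref{main}. \qed

\appendix
\section{A slowly swept parametric resonance}

Let $\vartheta>0$ be small and fixed, let $I\in[0.98,1.02]^2$, and put
\[
F(p)=\vartheta p\sqrt{(I_1-p)(I_2-p)},\qquad s=\vartheta/2+\e\tau .
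\]
We consider, in the variables $q=\log p$ and $\theta$, the system
\begin{equation}\label{ODE}
\dot p=-F(p)\sin\theta,\qquad\dot\theta=s-p-F'(p)\cos\theta,\qquad\theta(0)=-\pi/2 .
\end{equation}
Solutions can be exponentially sensitive to $q(0)$. They become well behaved when parametrized by the maximum of $q$.

\begin{lemma}\label{ode}
For small $\e$ and each $q_*\le\log0.8$ there are a solution on $[0,\infty)$ and a time $\tau_*\le3/\e$, smooth in $(q_*,I)$, with the following properties, uniformly in these parameters.
\begin{itemize}
\item[(i)] $p(0)\le e^{-c/\e}$ and $p\le p(\tau_*)=e^{q_*}$. For $\tau'\le\tau$ we have $p(\tau')\le C\e^{-1}(1+\tau)p(\tau)$.
\item[(ii)] $q=q_\infty(q_*,I)+O(1/s)$ for $s\ge4$, and $q_\infty-q_*$ and all its derivatives are bounded by $e^{o(1/\e)}$. If $e^{q_*}\ge1/2$, then $|e^{q_\infty}-e^{q_*}|\le C\sqrt\vartheta$ with an absolute constant.
\item[(iii)] The linearized system with a bounded source, and with $\delta\theta(0)$ and $\delta q(\tau_*)$ prescribed, has a unique solution. It is bounded by $e^{o(1/\e)}(1+\tau)^C$ times the size of the data. The same holds for the forward Cauchy problem from any time $\ge\tau_*$.
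\item[(iv)] The derivatives of $(q,\theta)$ of order $k\ge1$ in $(\tau,q_*,I)$ are bounded by $e^{o(1/\e)}(1+\tau)^{Ck}$. Those of $\tau_*$ are bounded by powers of $1/\e$.
\end{itemize}
\end{lemma}

\begin{proof}
For $p\le0.9$ we have $F\sim p$, $|F'|\le0.1$ and $|F''|\le1/2$.

\emph{Shooting.} Consider solutions with $p(0)<\vartheta/2$, for as long as $-\pi/2\le\theta\le0$ and $p\le0.9$. In this strip $p$ increases and $\dot\theta\ge s-1$, so the strip is left before $s=3$. Also
\begin{equation}\label{second}
\ddot\theta=\e+\big((1+F''\cos\theta)F+F'\dot\theta\big)\sin\theta .
\end{equation}
We make three observations.

First, a solution cannot touch $\theta=-\pi/2$ tangentially from inside. At such a point $p=s\ge\vartheta/2$, so $\ddot\theta=\e-F<0$.

Second, for $s\le3\vartheta/4$ and $\cos\theta=0.9$ we have $\dot\theta\le s-0.9F'(0)<0$. So $\cos\theta\le0.9$ and $\dot q\ge c$ up to that time. A solution which reaches $\theta=0$ thus has $p(0)\le e^{-c/\e}$.

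Third, let $\tau_*$ be the first time with $\theta=0$. By \eqref{second}, $\ddot\theta=\e+O(|\theta|)$ before $\tau_*$, so
\[
\theta(\tau_*-r)=-\dot\theta(\tau_*)\,r(1+O(r^2))+\tfrac12\e r^2(1+O(r^2)).
\]
This is negative for a small fixed $r$. Hence $\dot\theta(\tau_*)\ge c\e$.

Consider the values of $q(0)$ for which the solution stays in the open strip until it reaches $\theta=0$, with $p<0.9$. They form an open set. It contains all very negative values, since $\theta$ cannot return to $-\pi/2$ while $p<s$. Let $(-\infty,q^\dagger)$ be its unbounded component; then $q^\dagger\le-c/\e$. By the three observations, the solution at $q^\dagger$ also stays in the open strip and reaches $\theta=0$ transversally. By maximality it does so with $p=0.9$. So $q(\tau_*)$ takes every value $q_*<\log0.9$.

\emph{The linearization before $\tau_*$.} Put $U=p\,\delta q/F$ and $Z=-F\delta\theta$. With sources $f_1,f_2$, the linearized system is
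\[
\dot U=\frac{\cos\theta}FZ+\frac pFf_1,\qquad\dot Z=F^2(1+F''\cos\theta)U-Ff_2 .
\]
Both coefficients are nonnegative. Since $\dot q(\tau_*)=0$, it follows that $q(0)\mapsto q_*$ has positive derivative. So $q_*$ is a smooth parameter.

Let $\dot r=F^2(1+F''\cos\theta)-r^2\cos\theta/F$ with $r(0)=0$. As $p$ increases, $0\le r\le C\e^{-1}F^2$. The function $\tilde Z=Z-rU$ satisfies
\[
\dot{\tilde Z}=-\frac{r\cos\theta}F\tilde Z-Ff_2-\frac{rp}Ff_1,\qquad
\dot U=\frac{r\cos\theta}FU+\frac{\cos\theta}F\tilde Z+\frac pFf_1 .
\]
Solve the first equation forward and the second backward from $\tau_*$. For data of size one, $|\tilde Z|\le C\e^{-2}F$ and $|U|\le C\e^{-3}$. This proves (iii) on $[0,\tau_*]$, with bounds polynomial in $1/\e$.

Now differentiate \eqref{ODE} and the conditions $q(\tau_*)=q_*$, $\theta(\tau_*)=0$ repeatedly in the parameters. Using $\dot q(\tau_*)=0$ and $\dot\theta(\tau_*)\ge c\e$, we get (iv) on this interval by induction.

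\emph{The solution after $\tau_*$.} The Hamiltonian $\cH(p,\theta)=sp-p^2/2-F\cos\theta$ satisfies $\dot\cH=\e p$. Let $p_*,s_*$ be the values at $\tau_*$. The function $\cH(p,\theta)-\cH(p_*,0)$ vanishes at $\tau_*$, has derivative $\e(p-p_*)$, and is nonnegative whenever $p=p_*$. Since $p<p_*$ just after $\tau_*$, this function stays negative and $p<p_*$ for all later times.

The function $\cH(\cdot,0)$ is concave, so
\[
\cH_p(p,0)\ge s-s_*+c\e,\qquad F(p)(1-\cos\theta)\le(p_*-p)\cH_p(p,0).
\]
Also $-F'/F\le1/(0.98-p)$. It follows that
\begin{equation}\label{rot}
\dot\theta\ge\tfrac1{10}\cH_p(p,0)\ge\tfrac1{10}(s-s_*),\qquad (s-s_*+c\e)p\le\cH\le(s+1)p .
\end{equation}
As $\cH$ increases, $p\ge c\e p_*/(s+1)$. This completes (i).

If $p_*\ge1/2$, let $p_-=p_*-C\sqrt\vartheta$ with $C$ large. By concavity, $\cH(p_*,0)>\cH(p_-,\pi)$ at $s_*$. The function $\cH(p,\theta)-\cH(p_-,\pi)$ increases while $p>p_-$, and is nonpositive when $p=p_-$. Hence $p>p_-$ for all later times. This gives the last claim of (ii).

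\emph{The linearization after $\tau_*$.} Fix $\eta\in(0,1]$. The vector field has bounded derivatives in $(q,\theta,I)$. So the interval $s_*\le s\le s_*+\eta$ costs at most $e^{C\eta/\e}$ per derivative.

For $s\ge s_*+\eta$, use $\theta$ as the independent variable, and use $\mathcal E=\log(\cH/s)=q+O(1/s)$ in place of $q$. By \eqref{rot} this change is regular, with bounds depending on $\eta$, and
\[
\frac{d\mathcal E}{d\theta}=\e s^{-3}A_1,\qquad\frac{d\log s}{d\theta}=\e s^{-2}+\e s^{-3}A_2 .
\]
Here $A_1,A_2$ are functions of $(\mathcal E,1/s,\theta,I)$ with derivatives $O_\eta(1)$ along the solution. The Jacobian of this system is $\operatorname{diag}(0,-2\e s^{-2})+O_\eta(\e s^{-3})$, and $\int\e s^{-3}d\theta=O_\eta(1)$. By Gronwall's inequality and induction, all derivatives of $(\mathcal E,\log s)$ at fixed $\theta$, with respect to the initial values and to $I$, are $O_\eta(1)$.

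So $\mathcal E$ converges at the rate $O(1/s)$ to a limit $q_\infty$, whose derivatives obey the same bounds. Returning to the time $\tau$ costs a fixed power of $s/\e$ per derivative. Since $\eta$ is arbitrary, (ii), (iii) and (iv) follow.
\end{proof}

\end{document}
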